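\documentclass[reqno]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newenvironment{proof}[1][Proof]{\noindent{\textbf{#1} }}{\hfill$\Box$\medskip}
\newcommand{\sur}{\operatorname{sp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Edge distribution of graphs with no large cliques}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A graph without large cliques has a cut containing considerably more than half of its edges.

Specifically, we prove that every graph with $m$ edges and clique number at most $m^{1/6}$ has a cut of size at least $m/2+cm^{0.609}$, where $c>0$ is absolute. For every fixed $H$, this applies to large $H$-free graphs, where the previous exponent was $0.5001$.

For larger cliques we find the exact exponent. If $1/3\leq\alpha\leq1/2$, the least possible excess of the maximum cut over $m/2$, among graphs with $m$ edges and clique number at most $m^{\alpha}$, is
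\[
m^{3/4-\alpha/2+o(1)}.
\]

We also prove a conjecture of R\"{a}ty, Sudakov and Tomon: if a graph of order $n$ is far from every union of disjoint cliques, then this excess is at least of order $n^{5/4}$.
\end{abstract}

\section{Introduction}

Graphs are finite and simple, and undefined terms follow \cite{Bol98}. For a graph $G$ with $n$ vertices and $m$ edges, $\omega(G)$ is its clique number, $\lambda(G)$ is its least adjacency eigenvalue, and $p(G)=2m/n^{2}$ is its density. The \emph{surplus} $\sur(G)$ is the size of a largest cut minus $m/2$. We call $G$ \emph{$\varepsilon$-close to a union of cliques} if changing at most $\varepsilon n^{2}$ adjacencies turns it into a union of vertex-disjoint cliques.

Edwards \cite{Edw73} showed that $\sur(G)=\Omega(\sqrt m)$, and complete graphs show that this order is right. The following question goes back to Erd\H{o}s and Lov\'{a}sz (see \cite{Erd79} and \cite{Alo96}).

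\begin{problem}
\label{prob} Let $H$ be a fixed graph. How small can the surplus of an $H$-free graph with $m$ edges be?
\end{problem}

For dense graphs, Nikiforov answered this in \cite{Nik01}. In \cite{Nik04} he weakened the hypothesis as follows.

\begin{theorem}
\label{nik} Given $c>0$ and $r\geq3$, there are $\xi,\beta>0$ such that a graph of large order $n$, with $m\geq cn^{2}$ edges and fewer than $\xi n^{r}$ cliques of order $r$, has surplus at least $\beta m$.
\end{theorem}

Much less is known when the density tends to zero or the cliques are allowed to grow. Alon, Bollob\'{a}s, Krivelevich and Sudakov \cite{ABKS03} conjectured that in Problem \ref{prob} the exponent of $m$ always exceeds $3/4$; see also \cite{AKS05}. For $K_{r}$-free graphs, Glock, Janzer and Sudakov \cite{GJS23} obtained the exponent $1/2+3/(4r+2)$. The first exponent above $1/2$ that is independent of $H$ was $0.5001$, due to Zhang \cite{Zha25}. Jin, Milojevi\'{c}, Tomon and Zhang \cite{JMTZ25} then proved that $\omega(G)\leq m^{1/2-\delta}$ implies $\sur(G)\geq m^{1/2+\varepsilon}$ for large $m$ and some $\varepsilon=\varepsilon(\delta)>0$. These are the best general bounds known to us.

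Our starting point is a statement about eigenvalues.

\begin{theorem}
\label{main} For all $a>1$ and $b>4+1/(a-1)$, there exist $K,c>0$ with the following property. Let $\sigma\geq1$, and let $G$ be a graph of order $n$ and density $p$ with $\lambda(G)\geq-\sigma$.

If
\begin{equation}
np^{a}\geq K\sigma^{b}\quad\text{and}\quad np^{2}\geq K\sigma^{4},\label{hyp}
\end{equation}
then $\omega(G)\geq c\,np^{a}/\sigma^{2}$.
\end{theorem}

It yields our main contribution to Problem \ref{prob}.

\begin{theorem}
\label{free} There exists $c>0$ such that every graph $G$ with $m$ edges and $\omega(G)\leq m^{1/6}$ satisfies
\[
\sur(G)\geq cm^{0.609}.
\]
In particular, for every graph $H$, this holds for all $H$-free graphs with sufficiently many edges.
\end{theorem}

When larger cliques are allowed, the same method gives a bound that is sharp up to logarithmic factors.

\begin{theorem}
\label{sharp} For every $\gamma<7/12$, there exists $c>0$ such that every graph $G$ with $m\geq2$ edges satisfies
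\begin{equation}
\sur(G)\geq c\min\left\{ \frac{m^{3/4}}{\omega(G)^{1/2}(\log m)^{5/2}},\ m^{\gamma}\right\} .\label{lower}
\end{equation}
Consequently, for every $\alpha\in[1/3,1/2]$ we have $\sur(G)\geq m^{3/4-\alpha/2-o(1)}$ whenever $\omega(G)\leq m^{\alpha}$. For every such $\alpha$ and all large $m$, some graph with $m$ edges and $\omega(G)\leq m^{\alpha}$ has
\[
\sur(G)=O\left(  m^{3/4-\alpha/2}\sqrt{\log m}\right)  .
\]
\end{theorem}

Thus, for $\delta\leq1/6$, the optimal exponent in the theorem of \cite{JMTZ25} quoted above is $1/2+\delta/2$.

Our last result concerns dense graphs, with no restriction on the number of cliques. It was conjectured by R\"{a}ty, Sudakov and Tomon \cite{RST23}.

\begin{theorem}
\label{dense} For every $\varepsilon>0$, there exists $c>0$ such that every graph $G$ of order $n$ that is not $\varepsilon$-close to a union of cliques satisfies
\[
\sur(G)\geq cn^{5/4}.
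\]
\end{theorem}

As noted in \cite{RST23}, graphs obtained from de Caen's equiangular lines \cite{dCa00} show that the order $n^{5/4}$ is best possible. Bounds of the form $n^{1+\gamma}$ with a small $\gamma>0$ were given in \cite{Zha25} and \cite{JMTZ25}, following work of Balla, Hambardzumyan and Tomon \cite{BHT25}. The analogue for the least eigenvalue, with exponent $1/4-o(1)$, is proved in \cite{JMTZ25}.

We do not solve Problem \ref{prob}, and we do not expect $0.609$ to be the true exponent. Because of de Caen's graphs, our method cannot go beyond $5/8$.

Theorem \ref{main} is proved in Section \ref{sec:main}. Section \ref{sec:cuts} derives Theorems \ref{free} and \ref{sharp} from it, and Section \ref{sec:dense} contains the proof of Theorem \ref{dense}.

Several of our tools are borrowed. Using entrywise squares to compare the spectrum at different scales is the key idea of \cite{Zha25} and \cite{JMTZ25}. The passage from low rank to few induced paths, and the use of neighbourhoods to increase the density, also follow those papers. The second half of Lemma \ref{clique} is a variant of the bounds on the second eigenvalue of dense graphs in \cite{Bal21} and \cite{RST23}. To these we add three things:
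\begin{itemize}
\item a bound for products of any number of factors (Lemma \ref{product});
\item an extremal choice of subgraph, which replaces successive density increments;
\item a dual passage from cuts to eigenvalues (Lemmas \ref{reduce} and \ref{reduce2}), which loses nothing in the exponents.
\end{itemize}

\subsection{Notation}

For a vertex set $U$, we write $e(U)$ and $p(U)$ for the size and density of $G[U]$, and $\overline e(U)$ for the number of nonadjacent pairs in $U$. The indicator vector of $U$ is $\one_{U}$, and $\one$ is the all-ones vector. The neighbourhood and degree of a vertex $v$ are $\Gamma(v)$ and $d_{v}$. Logarithms are natural.

The adjacency matrix of $G$ is $A$, the identity matrix is $I$, and $J=\one\one^{T}$. We write $\Vert X\Vert_{F}$ for the Frobenius norm, $\langle X,Y\rangle$ for the corresponding inner product, and $X\circ Y$ for the entrywise product. The relation $X\preceq Y$ means that $Y-X$ is positive semidefinite. By Schur's product theorem, if $0\preceq X\preceq X^{\prime}$ and $0\preceq Y\preceq Y^{\prime}$, then $0\preceq X\circ Y\preceq X^{\prime}\circ Y^{\prime}$.

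Let $\sigma\geq1$. A graph of order $n$ is \emph{$\sigma$-tame} if there is a symmetric matrix $E$ with zero diagonal such that
\[
\max_{u,v}|E_{uv}|\leq2,\qquad\Vert E\Vert_{F}^{2}\leq n\sigma,\qquad B:=A+E+\sigma I\succeq0.
\]
We then denote the eigenvalues of $B$ by $\beta_{1},\dots,\beta_{n}$. They are nonnegative and sum to $n\sigma$. If $\lambda(G)\geq-\sigma$, then $G$ and all its induced subgraphs are $\sigma$-tame with $E=0$. A nonzero $E$ is needed only for Theorem \ref{dense}.

\section{\label{sec:main}Proof of Theorem \ref{main}}

We use one special case of the induced removal lemma of Alon, Fischer, Krivelevich and Szegedy \cite{AFKS00}.

\begin{lemma}
\label{removal} For every $\varepsilon>0$, there exists $\xi>0$ such that every graph of sufficiently large order $n$ with fewer than $\xi n^{3}$ induced paths of order $3$ is $\varepsilon$-close to a union of cliques.
\end{lemma}

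The next lemma says that the large eigenvalues of a tame graph carry only a small part of the trace of $B$. For $0<t\leq1$, set
\[
\tau(t)=\frac1n\sum_{\beta_{i}\geq tn}\beta_{i}.
\]

\begin{lemma}
[Product Lemma]\label{product} Let $G$ be a $\sigma$-tame graph of order $n$, let $0<t\leq1$, and let $k\geq1$ be an integer. If $(2/t)^{k}\leq n/(2^{9}\sigma^{2})$, then $\tau(t)\leq96\sigma^{1/k}$.
\end{lemma}

\begin{proof}
Write $\tau=\tau(t)$; we may assume $\tau\geq96$. Since $A$ has entries $0$ and $1$,
\[
B\circ B=B+(\sigma^{2}-\sigma)I+E^{\prime},\qquad E^{\prime}=(2A-J+E)\circ E,
\]
and $\Vert E^{\prime}\Vert_{F}^{2}\leq9n\sigma$. Let $F$ be the positive part of $E^{\prime}-\sigma^{2}I$. As $y-\sigma^{2}\leq y^{2}/(4\sigma^{2})$ for all real $y$, we have $\tr F\leq3n$. Setting $N=2\sigma^{2}I+F$ and $M=B+N$, we get
\begin{equation}
B\circ B\preceq M.\label{square}
\end{equation}

Let $\mu$ be the number of indices $i$ with $\beta_{i}\geq tn$, so that $\mu\leq\tau/t$. Let $X_{1}$ be the $n\times\mu$ matrix whose columns are the corresponding orthonormal eigenvectors, multiplied by $\sqrt{\beta_{i}}$. Then $X_{1}X_{1}^{T}\preceq B$ and $\Vert X_{1}\Vert_{F}^{2}=n\tau$.

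We construct $n\times\mu^{j}$ matrices $X_{j}$ with $X_{j}X_{j}^{T}\preceq B$. Given $X_{j}$, let $Y$ be the matrix whose $v$th row is the tensor product of the $v$th rows of $X_{j}$ and $X_{1}$. By Schur's theorem and (\ref{square}),
\[
YY^{T}=(X_{j}X_{j}^{T})\circ(X_{1}X_{1}^{T})\preceq M.
\]
Split $Y=X_{j+1}+Z$, where $X_{j+1}=BM^{-1}Y$ and $Z=NM^{-1}Y$. Since $0\preceq B\preceq M$ and $0\preceq N\preceq M$,
\[
X_{j+1}X_{j+1}^{T}\preceq BM^{-1}B\preceq B,\qquad ZZ^{T}\preceq NM^{-1}N\preceq N.
\]
The column space of $Z$ has dimension at most $\mu^{j+1}$. Taking traces on this space gives
\begin{equation}
\Vert Z\Vert_{F}^{2}\leq2\sigma^{2}\mu^{j+1}+3n.\label{error}
\end{equation}

Let $f_{j}(v)$ be the length of the $v$th row of $X_{j}$, and let $W=\{v:f_{1}(v)^{2}\geq\tau/2\}$. Define $g_{j}\in\mathbb{R}^{W}$ by $g_{j}(v)=f_{j}(v)/f_{1}(v)^{j-1}$. Then $\Vert g_{1}\Vert^{2}\geq n\tau/2$. The $v$th row of $Y$ has length $f_{j}(v)f_{1}(v)$, so the triangle inequality and (\ref{error}) give
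\begin{align*}
\Vert g_{j}\Vert-\Vert g_{j+1}\Vert &  \leq(2/\tau)^{j/2}\Vert Z\Vert_{F}\\
&  \leq\sqrt2\,\sigma\sqrt{\tau/2}\,(2/t)^{(j+1)/2}+\sqrt{3n}\,(2/\tau)^{j/2}.
\end{align*}
Sum this over $1\leq j<k$. By the hypothesis on $k$, and since $\tau\geq96$,
\[
\Vert g_{1}\Vert-\Vert g_{k}\Vert\leq4\sqrt2\,\sigma\sqrt{\tau/2}\,(2/t)^{k/2}+\sqrt{3n}\leq\tfrac12\sqrt{n\tau/2}.
\]
Therefore
\[
\frac{n\tau}{8}\leq\Vert g_{k}\Vert^{2}\leq(2/\tau)^{k-1}\Vert X_{k}\Vert_{F}^{2}\leq(2/\tau)^{k-1}n\sigma.
\]
This says that $(\tau/2)^{k}\leq4\sigma$, and so $\tau\leq8\sigma^{1/k}$.
\end{proof}

We shall apply the Product Lemma through the following consequence.

\begin{lemma}
\label{tail} There is an absolute constant $C_{0}$ such that the following holds. Let $G$ be a $\sigma$-tame graph of order $n$, and let $0<t\leq1$ and $0<\theta\leq1/2$. If $nt\geq2^{9}\sigma^{2+1/\theta}$, then
\[
\sum_{\beta_{i}<tn}\beta_{i}^{2}\leq C_{0}\left(  \frac{\sigma^{2}}{\sqrt n}+t^{1-\theta}\right)  n^{2}.
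\]
\end{lemma}

\begin{proof}
Set $Q=n/(2^{9}\sigma^{2})$ and $x_{0}=2Q^{-1/2}$. The eigenvalues below $2x_{0}n$ contribute at most $2x_{0}n\cdot n\sigma\leq100\sigma^{2}n^{3/2}$.

Every other eigenvalue in the sum lies in an interval $[xn,2xn)$, where $x=2^{-j}t>x_{0}$ and $j\geq1$. Fix such an $x$ and put $u=2/x$, so that $tu=2^{j+1}$. Let $k$ be the largest integer with $u^{k}\leq Q$; then $k\geq2$. By hypothesis, $\sigma^{1/\theta}\leq tQ<tu^{k+1}$, and hence
\[
\sigma^{1/k}\leq u^{\theta}(tu)^{\theta/k}\leq u^{\theta}(tu)^{\theta/2}.
\]
By the Product Lemma, the eigenvalues in $[xn,2xn)$ contribute at most
\[
2x\tau(x)n^{2}\leq384\,t^{1-\theta}(tu)^{3\theta/2-1}n^{2}\leq384\cdot2^{-j/4}t^{1-\theta}n^{2}.
\]
Summing over $j$ finishes the proof.
\end{proof}

The next two lemmas deal with graphs whose density is bounded away from zero.

\begin{lemma}
\label{close} For every $\varepsilon>0$, there exists $K$ such that every $\sigma$-tame graph of order $n\geq K\sigma^{4}$ is $\varepsilon$-close to a union of cliques.
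\end{lemma}

\begin{proof}
We choose $\delta$ small in terms of $\varepsilon$, then $t$ small in terms of $\delta$, and then $K$ large in terms of both. Note that
\begin{equation}
\Vert B-A\Vert_{F}\leq\sqrt{n\sigma}+\sigma\sqrt n\leq2n/\sqrt K.\label{BA}
\end{equation}
Let $\Pi$ be the orthogonal projection onto the span of the eigenvectors of $B$ with $\beta_{i}\geq tn$. Since $\Vert B\Vert_{F}\leq2n$, the rank of $\Pi$ is at most $4/t^{2}$. Lemma \ref{tail} with $\theta=1/2$, together with (\ref{BA}), gives $\Vert A-A\Pi\Vert_{F}\leq\delta n$.

The rows of $A\Pi$ lie in a ball of radius $\sqrt n$ in a space of dimension at most $4/t^{2}$. So we can partition $V(G)$ into at most $q=q(\delta,t)$ cells such that the rows within each cell are at distance at most $\delta\sqrt n$ from each other. Let $S$ be the orthogonal projection that averages a vector over each cell, and set $W=SAS$. Then $\Vert(I-S)A\Vert_{F}\leq2\delta n$, and so
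\[
\Vert A-W\Vert_{F}\leq\Vert(I-S)A\Vert_{F}+\Vert SA(I-S)\Vert_{F}\leq4\delta n.
\]
Call a pair $uv$ \emph{bad} if $|A_{uv}-W_{uv}|>1/10$, and call a vertex \emph{bad} if its cell has fewer than $\delta n/q$ elements. There are at most $1600\delta^{2}n^{2}$ bad pairs and at most $\delta n$ bad vertices.

Suppose that an induced path $uvw$ contains no bad pair and no bad vertex. Let $y_{u},y_{v},y_{w}$ be the uniform probability vectors on the cells of $u,v,w$, and put $x=y_{u}-y_{v}+y_{w}$. Then $\Vert x\Vert^{2}\leq9q/(\delta n)$, and
\[
x^{T}Ax=W_{uu}+W_{vv}+W_{ww}-2W_{uv}-2W_{vw}+2W_{uw}\leq-2/5.
\]
By (\ref{BA}), we get $x^{T}Bx\leq-2/5+18q/(\delta\sqrt K)<0$, which is impossible. Hence $G$ has at most $(1600\delta^{2}+\delta)n^{3}$ induced paths of order $3$, and Lemma \ref{removal} applies.
\end{proof}

\begin{lemma}
\label{clique} For every $c\in(0,1]$, there exists $K$ such that the following holds. If $\sigma\geq1$, and $G$ has order $n\geq K\sigma^{4}$, density at least $c$, and $\lambda(G)\geq-\sigma$, then $\omega(G)\geq cn/(40\sigma^{2})$.
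\end{lemma}

\begin{proof}
Apply Lemma \ref{close} with $\varepsilon=2^{-26}c^{2}$. The resulting union of cliques has at least $cn^{2}/4$ edges, so its largest part $T$ has $|T|\geq cn/2$. In $G$ we have $\sqrt{\overline e(T)}\leq2^{-12}|T|$.

Select $U\subset T$ maximizing $|U|-\sqrt{\overline e(U)}$, and write $N=|U|$ and $h=\overline e(U)$. Then $N\geq|T|/2$ and $\sqrt h\leq2^{-11}N$. Let $\overline A$ be the adjacency matrix of the complement of $G[U]$, and let $\overline d_{v}$ be the degrees in this complement. Deleting a vertex $v$ does not increase the maximized quantity, so $\sqrt h-(h-\overline d_{v})^{1/2}\leq1$. Hence $\overline d_{v}\leq2\sqrt h$.

Compressing $J-I-\overline A+\sigma I\succeq0$ to the orthogonal complement of $\one$, we obtain the positive semidefinite matrix $R$ with entries
\[
R_{uv}=(\sigma-1)I_{uv}-\overline A_{uv}+\frac{\overline d_{u}+\overline d_{v}-2h/N-\sigma+1}{N}.
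\]
The fraction is at most $4\sqrt h/N\leq2^{-9}$. So $R_{uu}\leq\sigma$, and $R_{uv}\leq-1/2$ whenever $\overline A_{uv}=1$. By Schur's theorem,
\[
0\leq\sum_{u,v}R_{uv}^{3}\leq N\sigma^{3}-\frac h4+N^{2}\left(  \frac{4\sqrt h}{N}\right)  ^{3}\leq N\sigma^{3}-\frac h4+\frac h{32},
\]
whence $h\leq5N\sigma^{3}$. The set $U^{\prime}$ of vertices with $\overline d_{v}\leq20\sigma^{3}$ therefore has size $N^{\prime}\geq N/2\geq cn/8$.

From now on we work in $U^{\prime}$. Put $k=\lceil4\sigma^{2}\rceil\leq5\sigma^{2}$, and suppose that a vertex $v$ has a set $S$ of $k$ non-neighbours. Let
\[
w=1+\sqrt k\leq4\sigma,\qquad x=\one_{\{v\}}+\frac{1}{\sqrt k}\one_{S}-\frac{w}{N^{\prime}}\one.
\]
Then $x$ is orthogonal to $\one$ and $\Vert x\Vert^{2}\leq2$. So $\lambda(G)\geq-\sigma$ gives $x^{T}\overline Ax\leq2\sigma$. On the other hand,
\[
x^{T}\overline Ax\geq2\sqrt k-\frac{2w^{2}\cdot20\sigma^{3}}{N^{\prime}}\geq4\sigma-\frac{640\sigma^{5}}{N^{\prime}}>2\sigma
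\]
if $K>2560/c$. This contradiction shows that every vertex of $U^{\prime}$ has fewer than $k$ non-neighbours in $U^{\prime}$. Choosing vertices greedily, we find a clique of order at least $N^{\prime}/k\geq cn/(40\sigma^{2})$.
\end{proof}

\begin{proof}
[Proof of Theorem \ref{main}]Here is the plan. We pass to a set $U$ maximizing $|U|p(U)^{a}$. In this set no neighbourhood is very dense, so there are few triangles. Hence the sum of the squared eigenvalues comes mostly from small eigenvalues. By Lemma \ref{tail}, this is possible only if $p(U)$ is bounded away from zero, and then Lemma \ref{clique} supplies the clique.

Now for the details. Let $U$ be a nonempty set maximizing $|U|p(U)^{a}$. Clearly $G[U]$ satisfies the first condition in (\ref{hyp}). If $a\geq2$, the second condition follows from the first. If $a<2$, it follows from $p(U)\geq p$ and $|U|p(U)^{a}\geq np^{a}$. So we may assume $U=V(G)$, that is,
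\begin{equation}
2e(S)\leq p\,n^{1/a}|S|^{2-1/a}\quad\text{for every }S\subset V(G).\label{extr}
\end{equation}
It suffices to find $c_{0}=c_{0}(a,b)>0$ such that $p\geq c_{0}$ for all sufficiently large $K$. Indeed, $n\geq K\sigma^{4}$, so after increasing $K$, Lemma \ref{clique} gives $\omega(G)\geq c_{0}n/(40\sigma^{2})$.

Put $B=A+\sigma I$ and $d=pn$. By (\ref{hyp}), $d\geq\sigma^{2}\geq\sigma$. By (\ref{extr}), $\one_{S}^{T}B\one_{S}\leq2d|S|$ for every $S$. For $x>0$, take $S=\{v:d_{v}\geq xd\}$. The Cauchy--Schwarz inequality for $B$ gives
\[
xd|S|\leq\one_{S}^{T}B\one\leq2d\sqrt{|S|n},
\]
so $|S|\leq4n/x^{2}$. Since $2-1/a<2$, integration yields
\[
\sum_{v}d_{v}^{2-1/a}\leq C_{1}nd^{2-1/a},
\]
with $C_{1}=C_{1}(a)$. Applying (\ref{extr}) to the neighbourhoods, we obtain
\[
\tr A^{3}=\sum_{v}2e(\Gamma(v))\leq C_{1}n^{3}p^{3-1/a}.
\]
Also $n\sigma^{3}\leq\sigma pn^{2}\leq n^{3}p^{3-1/a}$, by (\ref{hyp}). Hence, with $C_{2}=C_{1}+4$,
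\[
\sum_{i}\beta_{i}^{3}=\tr A^{3}+3\sigma pn^{2}+n\sigma^{3}\leq C_{2}n^{3}p^{3-1/a}.
\]

Set $t=2C_{2}p^{2-1/a}$. If $t>1$, then $p$ is bounded away from zero, so assume $t\leq1$. The eigenvalues $\beta_{i}\geq tn$ contribute at most $pn^{2}/2$ to $\sum_{i}\beta_{i}^{2}\geq pn^{2}$. Therefore
\begin{equation}
\sum_{\beta_{i}<tn}\beta_{i}^{2}\geq pn^{2}/2.\label{mass}
\end{equation}

Let $\theta=1/(b-2)<1/2$. Since $a\geq2-1/a$, we have $nt\geq np^{a}\geq K\sigma^{2+1/\theta}$, and Lemma \ref{tail} applies when $K\geq2^{9}$. The second condition in (\ref{hyp}) gives $\sigma^{2}/\sqrt n\leq p/\sqrt K$. So for $K\geq16C_{0}^{2}$, inequality (\ref{mass}) implies
\[
p/4\leq C_{0}t^{1-\theta}\leq2C_{0}C_{2}\,p^{(2-1/a)(1-\theta)}.
\]
The hypothesis $b>4+1/(a-1)$ is equivalent to $(2-1/a)(1-\theta)>1$. Thus $p\geq c_{0}(a,b)>0$, as required.
\end{proof}

\section{\label{sec:cuts}Cuts in graphs of arbitrary density}

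Here we derive Theorems \ref{free} and \ref{sharp}. Note that
\begin{equation}
4\sur(G)=\max\left\{  -x^{T}Ax:x\in\{-1,1\}^{V(G)}\right\}  ,\label{quad}
\end{equation}
and that $\sur(G)\geq1/2$ whenever $G$ has an edge.

Let $\mathcal{C}$ be the set of positive semidefinite $N\times N$ matrices with unit diagonal, where $N\geq2$. Let $M$ be a symmetric matrix with zero diagonal. We need two known facts. The first is semidefinite duality, in the form used for cuts by Delorme and Poljak \cite{DePo93}: there is a diagonal matrix $D$ with
\begin{equation}
M+D\succeq0\quad\text{and}\quad\tr D=\max_{X\in\mathcal{C}}\langle-M,X\rangle.\label{dual}
\end{equation}
The entries of $D$ are necessarily nonnegative. The second is the theorem of Charikar and Wirth \cite{ChWi04}: for an absolute constant $C$,
\begin{equation}
\max_{X\in\mathcal{C}}\langle-M,X\rangle\leq C\log N\max_{x\in\{-1,1\}^{N}}\left(  -x^{T}Mx\right)  .\label{CW}
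\end{equation}

They show that a graph of small surplus has an induced subgraph that keeps many of the edges and has no large negative eigenvalue.

\begin{lemma}
\label{reduce} There is an absolute constant $C$ such that the following holds. Let $G$ have $m$ edges, where $m$ is sufficiently large, and let $\sur(G)\leq m^{2/3}$. Then there exist $\sigma\geq1$ and $U\subset V(G)$ with
\[
\lambda(G[U])\geq-\sigma,\qquad|U|\sigma\leq C\sur(G)\log m,\qquad e(U)\geq\frac{m}{C(\log m)^{2}}.
\]
\end{lemma}

\begin{proof}
Delete the isolated vertices, so that at most $2m$ vertices remain. By (\ref{quad}), (\ref{dual}) and (\ref{CW}), there is a diagonal matrix $D$ with $A+D\succeq0$ and $\tr D=O(\sur(G)\log m)$. Let
\[
U_{0}=\{v:D_{vv}<1\},\qquad U_{i}=\{v:2^{i-1}\leq D_{vv}<2^{i}\}\quad(i\geq1).
\]
Only $O(\log m)$ of these sets are nonempty, and $\lambda(G[U_{i}])\geq-2^{i}$ for each nonempty one.

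For $i\geq1$, clearly $2^{i}|U_{i}|\leq2\tr D$. We check this for $i=0$ as well. If $uv$ is an edge, then $D_{uu}+D_{vv}\geq2$, so $U_{0}$ is independent. For $u\notin U_{0}$, put $S=\Gamma(u)\cap U_{0}$. Testing $A+D$ on $\one_{S}-\one_{\{u\}}$ gives $D_{uu}\geq|S|$. Every vertex of $U_{0}$ has a neighbour, and so $|U_{0}|\leq\tr D$.

Finally, $x\mapsto(x^{T}(A+D)x)^{1/2}$ is a seminorm. Applying the triangle inequality to $\one=\sum_{i}\one_{U_{i}}$, with the sum over the nonempty sets, we get
\[
\sqrt{2m}\leq\sum_{i}\sqrt{2e(U_{i})+\tr D}.
\]
Since $\tr D=O(m^{2/3}\log m)$, some $i$ satisfies $e(U_{i})=\Omega(m/(\log m)^{2})$. Take $U=U_{i}$ and $\sigma=2^{i}$.
\end{proof}

In the next two proofs, $U$ and $\sigma$ are given by Lemma \ref{reduce}, and we write
\[
n=|U|,\qquad p=p(U),\qquad h=2e(U),\qquad s=n\sigma.
\]
Then $n\geq\sqrt h$, and for all $a$ and $b$,
\begin{equation}
\frac{np^{a}}{\sigma^{b}}=\frac{h^{a}n^{b+1-2a}}{s^{b}}=\frac{h^{a}\sigma^{2a-1-b}}{s^{2a-1}}.\label{ratio}
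\end{equation}
In particular, $np^{2}/\sigma^{4}\geq h^{5/2}/s^{4}$. So the second condition in (\ref{hyp}) holds whenever $m$ is large and $\sur(G)\leq m^{0.62}$.

\medskip

\begin{proof}
[Proof of Theorem \ref{free}]By decreasing $c$, we may assume that $m$ is large. Suppose $\sur(G)\leq m^{0.609}$. Then $s\leq m^{0.609+o(1)}$ and $h\geq m^{1-o(1)}$.

First let $\sigma\leq m^{0.07}$. Take $a=3/2$ and $b=6.01$. By (\ref{ratio}),
\[
\frac{np^{a}}{\sigma^{b}}=\frac{h^{3/2}}{s^{2}\sigma^{4.01}}\geq m^{0.282-0.2807-o(1)},
\]
which tends to infinity. Theorem \ref{main} gives $\omega(G)=\Omega(h^{3/2}/s^{2})\geq m^{0.282-o(1)}$.

Now let $\sigma>m^{0.07}$. Take $a=2.79$ and $b=2a-1=4.58$, and note that $b>4+1/1.79$. By (\ref{ratio}),
\[
\frac{np^{a}}{\sigma^{b}}=\frac{h^{2.79}}{s^{4.58}}\geq m^{2.79-2.78922-o(1)},
\]
which again tends to infinity. Theorem \ref{main} gives $\omega(G)=\Omega(\sigma^{2.58})=\Omega(m^{0.18})$.

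Both cases contradict $\omega(G)\leq m^{1/6}$.
\end{proof}

\begin{proof}
[Proof of Theorem \ref{sharp}]For (\ref{lower}) we may assume that $m$ is large and $\sur(G)\leq m^{\gamma}$. Take $a=3/2$, and choose $b>6$ with $(b+1)/(2b)>\gamma$. By (\ref{ratio}) and $n\geq\sqrt h$,
\[
\frac{np^{a}}{\sigma^{b}}\geq\frac{h^{(b+1)/2}}{s^{b}}\geq m^{(b+1)/2-b\gamma-o(1)},
\]
which tends to infinity. Theorem \ref{main} gives $\omega(G)=\Omega(h^{3/2}/s^{2})$. Substituting the bounds for $h$ and $s$ from Lemma \ref{reduce}, we obtain (\ref{lower}). The second assertion follows, since $3/4-\alpha/2\leq7/12$ for $\alpha\geq1/3$.

It remains to construct the examples. Put $w=m^{\alpha}$, $N=\lceil\sqrt{5m}\rceil$ and $q=4(\log N)/w$. For large $m$ we have $1/N\leq q\leq1/2$. Let $G_{0}$ be the random graph of order $N$ in which each pair is a non-edge with probability $q$, independently. With probability $1-o(1)$, it has at least $N^{2}/5\geq m$ edges. For $k=\lfloor w\rfloor+1$, the expected number of $k$-cliques is at most $N^{k}e^{-qk(k-1)/2}=o(1)$.

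For a fixed bipartition, the size of the cut minus $e(G_{0})/2$ is a sum of independent variables bounded by $1/2$ in absolute value. Its mean is at most $N/4$, and its variance is at most $qN^{2}/8$. By Bernstein's inequality, it exceeds its mean by $2N\sqrt{qN}$ with probability at most $e^{-4N}$. There are at most $2^{N}$ bipartitions. Hence some $G_{0}$ has at least $m$ edges, $\omega(G_{0})\leq w$, and
\[
\sur(G_{0})\leq3N\sqrt{qN}=O\left(  m^{3/4-\alpha/2}\sqrt{\log m}\right)  .
\]

To obtain exactly $m$ edges, delete vertices one at a time until at most $m$ edges remain, and then add fewer than $N$ isolated edges. Deleting a vertex never increases the surplus, and each isolated edge adds $1/2$ to it.
\end{proof}

\section{\label{sec:dense}Cuts in dense graphs}

Using (\ref{CW}) would cost a logarithm in Theorem \ref{dense}. We avoid this by allowing a small perturbation of the adjacency matrix.

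\begin{lemma}
\label{reduce2} For every graph $G$, there exist a diagonal matrix $D$ and a symmetric matrix $E$ with zero diagonal and entries in $[-2,2]$ such that
\[
A+E+D\succeq0,\qquad\tr D\leq2\pi\sur(G),\qquad\Vert E\Vert_{F}^{2}\leq8\pi\sur(G).
\]
\end{lemma}

\begin{proof}
For $X\in\mathcal{C}$, set
\[
f(X)=\sum_{u,v}A_{uv}\left(  X_{uv}+X_{uv}^{2}\right)  .
\]
Let $x$ be the vector of signs of a centred Gaussian vector with covariance $X$, as in the rounding of Goemans and Williamson \cite{GoWi95}. Then $\mathbb{E}\,x_{u}x_{v}=(2/\pi)\arcsin X_{uv}$. Since $\arcsin y\leq y+y^{2}$ on $[-1,1]$, equation (\ref{quad}) gives
\[
f(X)\geq\sum_{u,v}A_{uv}\arcsin X_{uv}=\frac\pi2\,\mathbb{E}\,x^{T}Ax\geq-2\pi\sur(G).
\]

Let $X^{\ast}$ minimize $f$ on the compact convex set $\mathcal{C}$, and put $E=2A\circ X^{\ast}$. The gradient of $f$ at $X^{\ast}$ is $A+E$, so $X^{\ast}$ also minimizes $\langle A+E,X\rangle$ on $\mathcal{C}$. By (\ref{dual}), there is a diagonal matrix $D$ with $A+E+D\succeq0$ and
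\[
\tr D=-\langle A+E,X^{\ast}\rangle=-f(X^{\ast})-\tfrac14\Vert E\Vert_{F}^{2}.
\]
Thus $\tr D+\frac14\Vert E\Vert_{F}^{2}\leq2\pi\sur(G)$, and both terms on the left are nonnegative.
\end{proof}

\begin{proof}
[Proof of Theorem \ref{dense}]We may assume $\varepsilon\leq1$. Let $K$ be given by Lemma \ref{close} for $\varepsilon/2$. The graph $G$ has an edge, so by decreasing $c$ we may assume $n\geq32K$. Take $D$ and $E$ from Lemma \ref{reduce2}, and set
\[
\sigma=1+\frac{60\sur(G)}{\varepsilon n},\qquad U=\{v:D_{vv}\leq\sigma\}.
\]
Fewer than $\varepsilon n/2$ vertices lie outside $U$. In particular, $|U|\geq n/2$ and $\Vert E\Vert_{F}^{2}\leq|U|\sigma$. Restricting $A+E+D$ to $U$, we see that $G[U]$ is $\sigma$-tame.

Suppose $|U|\geq K\sigma^{4}$. Then $G[U]$ is $(\varepsilon/2)$-close to a union of cliques, by Lemma \ref{close}. Deleting the edges at the vertices outside $U$ shows that $G$ is $\varepsilon$-close to a union of cliques, contrary to the hypothesis.

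Hence $\sigma>(n/2K)^{1/4}\geq2$, and so
\[
\sur(G)=\frac{\varepsilon n(\sigma-1)}{60}\geq\frac{\varepsilon}{120(2K)^{1/4}}\,n^{5/4}.
\]
\end{proof}

\end{document}
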